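\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\CB}{\mathcal B}
\newcommand{\Inv}{\operatorname{Inv}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Elliptic Fixed Points]{Elliptic Fixed Points and Invariant Continua of Symplectomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a non-resonant elliptic fixed point of a symplectomorphism is never isolated as an invariant set, in any dimension. More precisely, either periodic orbits accumulate at the point, or every small neighborhood contains an invariant continuum joining the point to the boundary. The map need only be $C^1$ and defined near the point, and no twist or Diophantine condition is imposed. This extends to all dimensions a planar result of Le Calvez and Yoccoz. The analogous statement for volume preserving maps fails in dimension four.

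The proof rests on the crossing energy bound of Ginzburg and G\"urel, which does not depend on the order of iteration. We apply it in two neighborhoods of very different size, and compare it with the energy of a long chain of loops whose base points wind once around the fixed point.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and the main result}

\subsection{Introduction}
In this paper we prove that every neighborhood of a non-resonant elliptic fixed point of a symplectomorphism contains a compact invariant set other than the point. In other words, such a point is not \emph{locally maximal}. If periodic orbits do not accumulate at the point, we find uncountably many invariant continua through it.

The classical source of invariant sets near an elliptic point is perturbation theory. Under a twist condition, a sufficiently smooth map has small periodic orbits by the Birkhoff--Lewis theorem, \cite{BL,Mo}, and invariant tori by KAM theory. Without twist or arithmetic assumptions, both can be absent. There are Hamiltonian diffeomorphisms whose only ergodic measures are the volume and the Dirac masses at the fixed points; see \cite{FK,LRS}. In higher dimensions an elliptic point can be Lyapunov unstable, \cite{Do}, and can even attract an orbit, \cite{FMS}. This leaves a basic question: can \emph{every} other orbit leave a fixed neighborhood of the point, in the future or in the past?

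In dimension two it cannot. Le Calvez and Yoccoz \cite{LCY} showed that a locally maximal fixed point in the plane, unless it is a sink or a source, has an iterate whose fixed point index differs from one. This rules out irrationally elliptic points of area preserving maps. It is also the main step in their proof that a finitely punctured sphere has no minimal homeomorphism; see also \cite{Fr,LeC}. For holomorphic germs of one variable, P\'erez-Marco \cite{PM} constructed invariant continua joining an indifferent fixed point to the boundary of a given small disk, known in the non-linearizable case as hedgehogs.

In higher dimensions the fixed point index gives no obstruction, and the known extensions of the Le Calvez--Yoccoz theorem are global. Ginzburg and G\"urel \cite{GG:PR} proved that no fixed point of a Hamiltonian pseudo-rotation of $\CP^n$ is locally maximal. \c{C}ineli, Ginzburg, G\"urel and Mazzucchelli \cite{CGGM} proved the same for the closed orbits of a non-degenerate, dynamically convex Reeb flow on the sphere with finitely many closed orbits. These theorems use a hypothesis on all periodic orbits of the system and the Floer theory of a particular ambient space. To the best of our knowledge, the local question has remained open in every dimension greater than two.

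We answer it for all non-resonant rotation vectors, including the Liouville ones, and for many resonant vectors. The main tool comes from the paper \cite{GG:hyp} on hyperbolic fixed points. It is the fact that a gradient trajectory of the action needs a definite amount of energy to cross an isolating neighborhood, however large the period is.

\subsection{Main theorem}
Let $\varphi$ be a symplectomorphism defined near a fixed point $p$ in a symplectic manifold of dimension $2n\geq 2$. We call $p$ \emph{elliptic} with \emph{rotation vector} $\theta\in\T^n=\R^n/\Z^n$ if
\begin{equation}
\label{eq:elliptic}
D\varphi(p)=\diag\big(e^{2\pi i\theta_1},\ldots,e^{2\pi i\theta_n}\big)
\end{equation}
in some Darboux chart with values in $\C^n$. A \emph{positive resonance} is a relation
$$
m_1\theta_1+\cdots+m_n\theta_n=0\quad\text{in }\R/\Z
$$
with non-negative integers $m_l$, not all zero.

For instance, suppose that $D\varphi(p)$ has eigenvalues $e^{\pm2\pi i\theta_l}$, where $1,\theta_1,\ldots,\theta_n$ are linearly independent over $\Q$. Then $p$ is elliptic and has no resonances of any sign. The vector $(\alpha,\ldots,\alpha)$ with $\alpha$ irrational has no positive resonances either.

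\begin{Theorem}
\label{thm:main}
Let $p$ be an elliptic fixed point of a $C^1$-symplectomorphism $\varphi$, and assume that its rotation vector has no positive resonances. Then at least one of the following holds:
\begin{itemize}
\item[(i)] every neighborhood of $p$ contains an entire periodic orbit other than $p$;
\item[(ii)] for every sufficiently small compact neighborhood $U$ of $p$, there is a compact connected set $K$ such that
$$
p\in K\subset U,\qquad \varphi(K)=K,\qquad K\cap\partial U\neq\emptyset .
$$
\end{itemize}
In particular, $p$ is not locally maximal.
\end{Theorem}

In Case (i) the periods are unbounded, since $p$ is a non-degenerate fixed point of every iterate. For smooth maps, hyperbolic directions can be allowed. Denote by $E^c\subset T_pM$ the center subspace of $D\varphi(p)$, which corresponds to the eigenvalues on the unit circle. It is a symplectic subspace.

\begin{Corollary}
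\label{cor:center}
Let $p$ be a fixed point of a $C^\infty$-symplectomorphism. Assume that $E^c\neq0$ and that $D\varphi(p)|_{E^c}$ is elliptic without positive resonances. Then the conclusion of Theorem \ref{thm:main} holds.
\end{Corollary}

\begin{Corollary}
\label{cor:global}
Let $\varphi$ be a symplectomorphism of an arbitrary symplectic manifold $M$, with a fixed point as in Theorem \ref{thm:main} or Corollary \ref{cor:center}. Then $\varphi$ is not minimal on the complement of any finite invariant set. If $\varphi$ has finitely many periodic points, it has uncountably many invariant continua.
\end{Corollary}

\begin{Remark}[Flows]
These results apply to the return map of a closed characteristic $\gamma$ on any smooth hypersurface in a symplectic manifold. This includes closed Reeb orbits and closed Finsler geodesics. If the linearized return map is as in Corollary \ref{cor:center}, every neighborhood of $\gamma$ in the hypersurface contains infinitely many compact invariant sets. Nothing is assumed about the other closed orbits, and the hypersurface need not be compact or of contact type.
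\end{Remark}

\subsection{Discussion}
Two examples show that neither the symplectic condition nor the resonance condition can be dropped. Both use the following observation. Suppose that $\varphi(0)=0$ and that a continuous function $h$ satisfies $h(\varphi(z))>h(z)$ for all small $z\neq0$. On a small compact invariant set, $h$ can attain its maximum and its minimum only at $0$. Hence $0$ is locally maximal.

\begin{Example}[Volume preserving maps]
The vector field
$$
\dot z_1=\big(|z_1|^2+2|z_2|^2\big)z_1,\qquad
\dot z_2=-\big(2|z_1|^2+|z_2|^2\big)z_2
$$
on $\C^2$ is divergence free. Away from the origin, $h=|z_1|^2-|z_2|^2$ strictly increases along it. Compose its local time-one map with any diagonal unitary matrix. The result is a real analytic, volume preserving germ with that matrix as its linear part, and the origin is locally maximal.
\end{Example}

\begin{Example}[Opposite rotation numbers]
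\label{ex:opposite}
Write $z=x+iy\in\C^2$ and set $H=|z|^2\,x\cdot y$. Along the flow $\dot x=\partial_yH$, $\dot y=-\partial_xH$, the function $h=|x|^2-|y|^2$ has derivative
$$
2|z|^4+8(x\cdot y)^2 .
$$
The simultaneous rotation of $x\in\R^2$ and $y\in\R^2$ by the angle $2\pi\alpha$ is symplectic and preserves $h$. Its composition with the local time-one map of $H$ has a locally maximal elliptic fixed point with rotation vector $(\alpha,-\alpha)$.
\end{Example}

We do not settle the positively resonant case in general. For example, we do not know whether a point with irrational rotation vector $(\alpha,-2\alpha)$ can be locally maximal. For this reason Theorem \ref{thm:main} does not contain the global theorems of \cite{GG:PR,CGGM}, which also cover such points in their settings.

Several ingredients of the proof come from earlier work. The crossing energy bound was introduced in \cite{GG:hyp}, and extended to locally maximal fixed points and sets in \cite{GG:PR,CGG:entropy}. Allais \cite{Al} proved a version for generating functions. Theorem \ref{thm:energy} below is a variant of these results and is not new in substance. The discrete action is due to Chaperon \cite{Ch}. The index relation \eqref{eq:extremal} is the extremal partition condition used in \cite{CGG:curves} to detect non-zero pair-of-pants products. Testing a high iterate on a small, slowly traversed circle is an idea from Hingston's treatment of degenerate extrema, \cite{Hi}.

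What we add is a way to make that test work at a non-degenerate point. A suitable iterate $\varphi^k$ resembles a degenerate extremum, but only on a neighborhood that shrinks uncontrollably with $k$. The crossing energy bound, applied at two scales, replaces all estimates on the size of this neighborhood.

\section{Preliminaries}

In this section we fix notation and describe the finite-dimensional variational problem used in the proof.

\subsection{Conventions and notation}
We identify $\R^{2n}$ with $\C^n$ by $z=(x,y)=x+iy$, and use the form $\sum dx_l\wedge dy_l$. Until Section \ref{sec:cor}, the map $\varphi$ is as in Theorem \ref{thm:main}, with $p=0$ and \eqref{eq:elliptic} satisfied. Each $\theta_l$ is irrational, and we represent it by a number in $(0,1)$. All norms and gradients are Euclidean.

For a compact set $U$ in the domain of $\varphi$, let $\Inv(U)$ be the union of the bi-infinite orbits contained in $U$. This set is compact, and $\varphi$ maps it homeomorphically onto itself. A compact neighborhood $V$ of $0$ is \emph{isolating} if $\Inv(V)\subset\Int V$. We do not require that $\Inv(V)=\{0\}$.

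\begin{Lemma}
\label{lemma:top}
Let $U$ be a compact neighborhood of $0$, and let $K$ be the connected component of $0$ in $\Inv(U)$. Then $\varphi(K)=K$. If $K\cap\partial U=\emptyset$, then $U$ contains an isolating neighborhood of $0$.
\end{Lemma}

\begin{proof}
The first assertion holds because $\varphi$ is a homeomorphism of $\Inv(U)$ fixing $0$. In a compact metric space, a component is the intersection of the open and closed sets containing it. So, if $K\subset\Int U$, there is a set $C$, open and closed in $\Inv(U)$, with $K\subset C\subset\Int U$. Let $V$ be a closed neighborhood of $C$, small enough that $V\subset U$ and $V\cap\Inv(U)=C$. Then $\Inv(V)\subset C\subset\Int V$.
\end{proof}

The resonance condition is used through the next lemma.

\begin{Lemma}
\label{lemma:arith}
For every integer $r\geq2$ there is an integer $k\geq1$ such that
\begin{equation}
\label{eq:k}
k\theta_l-\lfloor k\theta_l\rfloor>1-1/r\quad\text{for all } l.
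\end{equation}
\end{Lemma}

\begin{proof}
Let $\Lambda=\{m\in\Z^n\mid m\cdot\theta\in\Z\}$ and let $L$ be its real span. By Kronecker's theorem, the closure of $\{k\theta\mid k\geq1\}$ in $\T^n$ is the annihilator of $\Lambda$. In particular, it contains the image of $L^\perp$.

The intersection of $L$ with the closed positive orthant is a rational polyhedral cone. If it were non-zero, it would contain a non-zero rational vector. A positive multiple of this vector would lie in $\Lambda$, giving a positive resonance. Thus $L$ is disjoint from the standard simplex. Separating the two, we find $u\in L^\perp$ with all coordinates positive. For small $t>0$, the point $-tu$ lies in the open cube $(-1/r,0)^n$. Hence so does $k\theta$ modulo $\Z^n$, for some $k\geq1$.
\end{proof}

\subsection{The discrete action}
Set
$$
\alpha_l=2\pi\theta_l/5\in(0,\pi/2),\qquad
R=\diag\big(e^{i\alpha_1},\ldots,e^{i\alpha_n}\big).
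$$
Define $\sigma_j$, periodically in $j\in\Z$ with period five, by
$$
\sigma_0=\sigma_1=\sigma_2=\sigma_3=R,\qquad \sigma_4=\varphi\circ R^{-4}.
$$
Then $\sigma_4\circ\cdots\circ\sigma_0=\varphi$, and $D\sigma_j(0)=R$ for all $j$.

Write $\sigma_j(x,y)=(X,Y)$. Since $\cos\alpha_l\neq0$, the graph of $\sigma_j$ is parametrized near the origin by $(X,y)$. The form $Y\,dX+x\,dy$ is closed on the graph, and so it equals $dS_j$ for a $C^2$-function $S_j(X,y)$ with $S_j(0)=0$. We cut off $S_j$ away from the origin and regard it as a compactly supported function on $\R^{2n}$.

Fix a closed ball $B$ centered at $0$, of radius $\beta$, so small that for all $(x,y)$ and $(X,Y)$ in $B$ we have
\begin{equation}
\label{eq:gen}
\sigma_j(x,y)=(X,Y)\iff x=\partial_yS_j(X,y)\ \text{ and }\ Y=\partial_XS_j(X,y).
\end{equation}
We have $dS_j(0)=0$, and the quadratic part of every $S_j$ at the origin is
$$
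\sum_l\Big(X_ly_l\sec\alpha_l+\tfrac12\big(X_l^2+y_l^2\big)\tan\alpha_l\Big).
$$

Let $E_k$ be the space of sequences $z=(z_j)$, where $z_j=(x_j,y_j)\in\R^{2n}$ and $j\in\Z/5k\Z$. We call its elements \emph{loops}. The \emph{action} is the $C^2$-function
$$
F_k(z)=\sum_{j\in\Z/5k\Z}\big(S_j(x_{j+1},y_j)-x_j\cdot y_j\big).
$$
Its partial derivatives are
\begin{equation}
\label{eq:grad}
\frac{\partial F_k}{\partial y_j}=\partial_yS_j(x_{j+1},y_j)-x_j,\qquad
\frac{\partial F_k}{\partial x_{j+1}}=\partial_XS_j(x_{j+1},y_j)-y_{j+1}.
\end{equation}
By \eqref{eq:gen}, a loop in $B$ is a critical point exactly when $z_{j+1}=\sigma_j(z_j)$ for all $j$. The points $z_0,z_5,z_{10},\ldots$ then form a periodic orbit of $\varphi$. The zero loop is critical, and $F_k(0)=0$.

\begin{Lemma}
\label{lemma:index}
The critical point $0$ of $F_k$ is non-degenerate, with Morse index
$$
d_k=5kn-\sum_l\big(2\lfloor k\theta_l\rfloor+1\big).
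$$
If $k$ satisfies \eqref{eq:k}, then
\begin{equation}
\label{eq:extremal}
d_{kr}=rd_k-n(r-1).
\end{equation}
\end{Lemma}

\begin{proof}
The Hessian splits over $l$, so we may compute the index with $n=1$. Consider the complexified Fourier mode $e^{ij\tau}$, where $\tau=2\pi m/(5k)$ and $m\in\Z/5k\Z$. On this mode the Hessian is the Hermitian matrix
$$
\begin{pmatrix}
\tan\alpha & e^{-i\tau}\sec\alpha-1\\
e^{i\tau}\sec\alpha-1 & \tan\alpha
\end{pmatrix}.
$$
Its trace is positive. Its determinant is $2(\cos\tau/\cos\alpha-1)$, which is non-zero because $\theta$ is irrational. The determinant is positive exactly when $m$ has a representative with $|m|<k\theta$, and there are $2\lfloor k\theta\rfloor+1$ such modes. Each remaining mode contributes one negative eigenvalue. This proves the formula for $d_k$.

Condition \eqref{eq:k} gives $\lfloor rk\theta_l\rfloor=r\lfloor k\theta_l\rfloor+r-1$, and \eqref{eq:extremal} follows.
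\end{proof}

The vector field $-\nabla F_k$ is $C^1$ and globally Lipschitz. Let $W^u_k$ and $W^s_k$ be the unstable and stable manifolds of $0$ for its flow. They are injectively immersed $C^1$-manifolds of dimensions $d_k$ and $\dim E_k-d_k$. Their tangent spaces at $0$ are, respectively, the negative and positive eigenspaces of the Hessian. We have $F_k<0$ on $W_k^u\setminus\{0\}$ and $F_k>0$ on $W_k^s\setminus\{0\}$.

\subsection{Concatenation of loops}
\label{sec:concat}
Let $r\geq3$, and let $\mathbf z=(z^\nu)$ be a collection of loops in $E_k$ indexed by $\nu\in\Z/r\Z$. Its \emph{concatenation} $w(\mathbf z)\in E_{kr}$ is the loop with coordinates
$$
x_{5k\nu+j}=x^\nu_j\quad(1\leq j\leq5k),\qquad
y_{5k\nu+j}=y^\nu_j\quad(0\leq j\leq5k-1).
$$
The map $w\colon(E_k)^r\to E_{kr}$ permutes coordinates, and so it is a linear isomorphism. Denote by
$$
b(\mathbf z)=(z^\nu_0)_{\nu}\in(\R^{2n})^r
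$$
the collection of \emph{base points}.

Compare $F_{kr}(w(\mathbf z))$ with $\sum F_k(z^\nu)$. The terms involving $S_j$ are identical. So are the products $x_j\cdot y_j$, except that $x_0^\nu\cdot y_0^\nu$ is replaced by $x_0^{\nu-1}\cdot y_0^\nu$ in the concatenation. Therefore,
\begin{equation}
\label{eq:concat}
F_{kr}\big(w(\mathbf z)\big)=\sum_\nu F_k(z^\nu)+Q\big(b(\mathbf z)\big).
\end{equation}
Here, for $b=(b^\nu)$ with $b^\nu=(\xi^\nu,\eta^\nu)$, we have set
$$
Q(b)=\sum_{\nu\in\Z/r\Z}\eta^\nu\cdot\big(\xi^\nu-\xi^{\nu-1}\big).
$$
This quadratic form is a discrete symplectic area. It does not depend on $k$ or $\varphi$.

The kernel of $Q$ consists of the constant sequences, and $Q$ changes sign under $\eta\mapsto-\eta$. Hence the sum $P$ of its positive eigenspaces satisfies
\begin{equation}
\label{eq:dimP}
\dim P=n(r-1).
\end{equation}
Let $\Pi$ be the orthogonal projection onto $P$. Then
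\begin{equation}
\label{eq:proj}
Q(b)\leq Q(\Pi b)\quad\text{for all } b.
\end{equation}

Finally, fix a unit vector $e\in\R^n$ and define the \emph{test loop} $v=(v^\nu)$ by
$$
v^\nu=\Big(\cos\frac{2\pi\nu}{r}\;e,\ -\sin\frac{(2\nu-1)\pi}{r}\;e\Big).
$$
The $\nu$th component of $\nabla Q$ is $(\eta^\nu-\eta^{\nu+1},\,\xi^\nu-\xi^{\nu-1})$. The addition formulas give $\nabla Q(v)=2\sin(\pi/r)\,v$. Thus, using $r\geq3$, we have
\begin{equation}
\label{eq:v}
v\in P,\qquad |v|^2=r,\qquad |v^\nu|\leq\sqrt2,\qquad Q(v)=r\sin(\pi/r)\leq\pi .
\end{equation}

\section{Isolating neighborhoods}

Here we establish the crossing energy bound in the form we need, and deduce from it a compactness property of $W^u_k$ and $W^s_k$.

\subsection{Setting}
Let $V\subset\Int B$ be an isolating neighborhood of $0$. Put $V_j=V$ when $j$ is divisible by five, and $V_j=B$ otherwise. Consider the compact set
$$
\CB_k(V)=\{z\in E_k\mid z_j\in V_j\text{ for all }j\}.
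$$

\begin{Theorem}[Crossing energy; cf.\ \cite{GG:hyp,GG:PR,Al}]
\label{thm:energy}
There is a constant $c(V)>0$ such that, for every $k\geq1$ and every $z\in W_k^u\cup W_k^s$,
$$
z\notin\CB_k(V)\quad\Longrightarrow\quad|F_k(z)|\geq c(V).
$$
\end{Theorem}

\begin{Corollary}
\label{cor:compact}
Assume in addition that $V$ contains no periodic orbit other than $0$, and let $0<a<c(V)$. Then, for every $k$, the sets
$$
\{z\in W_k^u\mid F_k(z)\geq-a\}\quad\text{and}\quad\{z\in W_k^s\mid F_k(z)\leq a\}
$$
lie in $\CB_k(V)$ and are compact in the manifold topology of $W_k^u$ and $W_k^s$.
\end{Corollary}

\begin{proof}
The inclusions follow from the theorem. We prove compactness for $W_k^u$; for $W_k^s$, reverse the flow.

Let $D\subset W_k^u$ be a closed disk with $0$ in its interior. Then $F_k\leq-\epsilon$ on $\partial D$ for some $\epsilon>0$. The only critical point in $\CB_k(V)$ is $0$. Hence $|\nabla F_k|^2\geq\lambda$ on the compact set $\CB_k(V)\cap\{F_k\leq-\epsilon\}$, for some $\lambda>0$.

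A point of $W_k^u\setminus D$ with $F_k\geq-a$ is reached from $\partial D$ by an arc of the flow lying in that compact set. The duration of the arc is therefore at most $a/\lambda$. So our set is a closed subset of the image of $D\times[0,a/\lambda]$ under the flow, and this image is compact in $W^u_k$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:energy}}
The function
$$
\delta(z)=\min_j\dist\big(z_j,\R^{2n}\setminus V_j\big)
$$
on $E_k$ is $1$-Lipschitz, and it is positive exactly on the interior of $\CB_k(V)$. We claim that there is $\kappa>0$ such that, for all $k$,
\begin{equation}
\label{eq:collar}
z\in\CB_k(V)\ \text{ and }\ \delta(z)\leq\kappa\quad\Longrightarrow\quad|\nabla F_k(z)|\geq\kappa .
\end{equation}

Suppose not. Then there are loops in $\CB_k(V)$, with $k$ allowed to vary, along which both $\delta$ and $|\nabla F_k|$ tend to zero. View them as sequences indexed by $\Z$. After shifting the index by multiples of five and passing to a subsequence, we may assume that the minimum defining $\delta$ is attained at a fixed $j_0\in\{0,\ldots,4\}$. A diagonal subsequence converges termwise to a sequence $(z_j)_{j\in\Z}$ with $z_j\in V_j$ and $z_{j_0}\notin\Int V_{j_0}$.

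All expressions in \eqref{eq:grad} vanish on the limit, and so $z_{j+1}=\sigma_j(z_j)$ by \eqref{eq:gen}. Thus $(z_{5m})_{m\in\Z}$ is an orbit of $\varphi$ contained in $V$. Since $V$ is isolating, this orbit lies in $\Int V$. For $1\leq j\leq4$ we also have $z_{5m+j}=R^jz_{5m}\in\Int B$. This contradicts $z_{j_0}\notin\Int V_{j_0}$ and proves \eqref{eq:collar}. Note that $\delta(0)>\kappa$, because $\nabla F_k(0)=0$.

Now let $z\in W_k^u\cup W_k^s$ lie outside $\CB_k(V)$, and follow the gradient trajectory from $0$ to $z$. It contains an arc in $\CB_k(V)$ which starts at $\delta=\kappa$, ends at $\delta=0$, and satisfies $\delta\leq\kappa$ throughout. This arc has length at least $\kappa$, and $|\nabla F_k|\geq\kappa$ on it. Hence $F_k$ changes by at least $\kappa^2$ along the arc. As $F_k$ is monotone along the whole trajectory, the theorem holds with $c(V)=\kappa^2$. \qed

\section{Proof of the main theorem}

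\subsection{Idea of the proof}
Assume for the moment that $0$ is locally maximal. We look for $r$ loops in $W^u_k$ whose concatenation lies in $W^s_{kr}$. By \eqref{eq:extremal}, such collections depend on $n(r-1)=\dim P$ parameters. A degree argument lets us prescribe the projection of their base points to $P$, and we set it equal to $\rho v$.

The total energy of the resulting collection is at most $\pi\rho^2$. A first application of Theorem \ref{thm:energy} gives the compactness needed for the degree argument, with $\rho$ independent of $k$ and $r$.

On the other hand, a fixed proportion of the base points lie at distance more than $\rho/2$ from the origin. A second application of Theorem \ref{thm:energy}, in a much smaller neighborhood, shows that each of the corresponding loops costs a definite amount of energy. The total energy is then bounded below by a multiple of $r$, which is impossible for large $r$.

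\subsection{Proof of Theorem \ref{thm:main}}
Suppose that both (i) and (ii) fail. Since (ii) fails, Lemma \ref{lemma:top} shows that every neighborhood of $0$ contains an isolating neighborhood of $0$. Since (i) fails, the sufficiently small ones contain no periodic orbit other than $0$. We make the following choices, in this order.

\begin{enumerate}
\item Take an isolating neighborhood $V\subset\Int B$ of $0$ containing no other periodic orbit.
\item Take $\rho>0$ such that $\pi\rho^2<c(V)$.
\item Take an isolating neighborhood $V'\subset\Int B$ of $0$ contained in the ball of radius $\rho/2$ about $0$.
\item Take an integer $r\geq3$ such that
\begin{equation}
\label{eq:r}
r>\frac{5\pi\beta\rho}{c(V')} ,
\end{equation}
where $\beta$ is the radius of $B$.
\item Take $k$ satisfying \eqref{eq:k} for this $r$, using Lemma \ref{lemma:arith}.
\end{enumerate}
We can choose $k$ last only because $c(V)$ and $c(V')$ do not depend on it.

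\begin{Lemma}
\label{lemma:chain}
There is a collection $\mathbf z=(z^\nu)$ of $r$ loops in $W_k^u\cap\CB_k(V)$ such that
$$
\Pi b(\mathbf z)=\rho v\qquad\text{and}\qquad\sum_\nu|F_k(z^\nu)|\leq\pi\rho^2 .
$$
\end{Lemma}

\begin{proof}
Consider the $C^1$-map
$$
\Phi\colon(W_k^u)^r\times W_{kr}^s\to E_{kr}\times P,\qquad
\Phi(\mathbf z,\zeta)=\big(w(\mathbf z)-\zeta,\ \Pi b(\mathbf z)\big).
$$
Its domain is a manifold without boundary, of dimension $rd_k+\dim E_{kr}-d_{kr}$. By \eqref{eq:extremal} and \eqref{eq:dimP}, this is also the dimension of the target. Let $I$ be the segment formed by the points $(0,sv)$ with $0\leq s\leq\rho$.

First, we show that $\Phi^{-1}(I)$ is compact. Let $\Phi(\mathbf z,\zeta)=(0,sv)$. We have $F_k(z^\nu)\leq0$ and $F_{kr}(\zeta)\geq0$. Hence \eqref{eq:concat}, \eqref{eq:proj} and \eqref{eq:v} give
\begin{equation}
\label{eq:total}
|F_{kr}(\zeta)|+\sum_\nu|F_k(z^\nu)|=Q\big(b(\mathbf z)\big)\leq Q(sv)\leq\pi s^2 .
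\end{equation}
Each term on the left is at most $a=\pi\rho^2<c(V)$. By Corollary \ref{cor:compact}, applied to $k$ and to $kr$, the closed set $\Phi^{-1}(I)$ is compact, and all the loops $z^\nu$ occurring in it lie in $\CB_k(V)$.

Next, we examine the preimage of $(0,0)$. For $s=0$, every term in \eqref{eq:total} vanishes, and so $\mathbf z=0$ and $\zeta=0$. We claim that $D\Phi$ is invertible at this point. Let $(\dot{\mathbf z},\dot\zeta)$ lie in its kernel, so that $\dot\zeta=w(\dot{\mathbf z})$ and $\Pi b(\dot{\mathbf z})=0$. Denote by $q_k$ the quadratic part of $F_k$ at $0$. Taking quadratic parts in \eqref{eq:concat}, we get
$$
q_{kr}(\dot\zeta)=\sum_\nu q_k(\dot z^\nu)+Q\big(b(\dot{\mathbf z})\big)\leq0 .
$$
Here we used \eqref{eq:proj} and the fact that $q_k$ is negative definite on $T_0W^u_k$. But $q_{kr}$ is positive definite on $T_0W^s_{kr}$. Thus $\dot\zeta=0$, and then $\dot{\mathbf z}=0$ because $w$ is an isomorphism. This proves the claim.

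Let $\Omega$ be a relatively compact open neighborhood of $\Phi^{-1}(I)$. Then $I$ is disjoint from $\Phi(\partial\Omega)$, and so the mod $2$ degree of $\Phi|_\Omega$ is constant along $I$. We have just seen that it equals one at $(0,0)$. Therefore $(0,\rho v)$ has a preimage, and \eqref{eq:total} gives the required bound.
\end{proof}

Let $\mathbf z$ be given by the lemma, and write $b^\nu=z_0^\nu$. Since $v\in P$, we obtain from \eqref{eq:v} that
$$
\rho r=\langle\rho v,v\rangle=\langle b(\mathbf z),v\rangle\leq\sqrt2\,\sum_\nu|b^\nu| .
$$
Let $N$ be the number of indices $\nu$ with $b^\nu\notin V'$. For these indices $|b^\nu|\leq\beta$, because $b^\nu\in V\subset B$. For all other indices $|b^\nu|\leq\rho/2$. Hence
$$
\frac{\rho r}{\sqrt2}\leq N\beta+\frac{\rho r}{2},
\qquad\text{and so}\qquad
N\geq\frac{\rho r}{5\beta}.
$$

Each of these $N$ loops belongs to $W_k^u$ and lies outside $\CB_k(V')$. By Theorem \ref{thm:energy}, it satisfies $|F_k(z^\nu)|\geq c(V')$. Thus
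$$
\pi\rho^2\geq\sum_\nu|F_k(z^\nu)|\geq\frac{\rho r}{5\beta}\,c(V'),
$$
contrary to \eqref{eq:r}. Hence (i) or (ii) holds. In either case, every neighborhood of $0$ contains a compact invariant set with a point other than $0$. \qed

\subsection{Proofs of the corollaries}
\label{sec:cor}

\begin{proof}[Proof of Corollary \ref{cor:center}]
The center manifold theorem (see \cite{HPS}) provides a $C^4$-submanifold $Z$ through $p$, tangent to $E^c$, such that $\varphi$ restricts to a local diffeomorphism of $Z$ at $p$. The symplectic form restricts to a closed $C^3$-form on $Z$. It is non-degenerate near $p$, because $E^c$ is symplectic. Moser's proof of the Darboux theorem gives a Darboux chart on $Z$ of class at least $C^1$. After a linear symplectic change of this chart, $\varphi|_Z$ satisfies the hypotheses of Theorem \ref{thm:main}.

Small invariant sets of $\varphi|_Z$ are invariant under $\varphi$. If $U$ is a small compact neighborhood of $p$ in $M$, then $U\cap Z$ is a small compact neighborhood of $p$ in $Z$, and its boundary in $Z$ is contained in $\partial U$. So each of (i) and (ii) for $\varphi|_Z$ implies the same statement for $\varphi$.
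\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:global}]
Let $A$ be a finite invariant set. Choose a small closed coordinate ball $U$ about $p$ with $U\cap A\subset\{p\}$. It contains an entire orbit other than $p$. This orbit lies in $M\setminus A$ and is not dense there.

If $\varphi$ has finitely many periodic points, then (i) fails, and so (ii) holds. For each small $t>0$ we get an invariant continuum whose greatest distance from $p$, measured in a fixed chart, is exactly $t$. These continua are pairwise distinct.
\end{proof}

\end{document}
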